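\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\pdim}{pdim}
\DeclareMathOperator{\grade}{grade}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Short free resolutions and complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $I$ be a homogeneous ideal in a polynomial ring $R$ of characteristic zero, and let $p=\pdim R/I$. We prove that if $I$ is not a complete intersection, then the singular locus of $R/I$ has height $O(p\log 2p)$. The ideal need not be perfect, and the bound does not involve the number or the degrees of its generators. It is optimal up to the logarithm. In particular, a smooth subvariety of $\PP^N$ either is a complete intersection or has projective dimension at least a constant times $N/\log N$.
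\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A structure theorem for a family of ideals usually forces its members to be singular in small codimension. Suppose that an ideal in a regular local ring is not a complete intersection. If it is perfect of grade two, the Hilbert--Burch theorem shows that its singular locus has height at most $6$. If it is Gorenstein of grade three, the theorem of Buchsbaum and Eisenbud \cite{BE} gives the bound $10$. Huneke and Ulrich \cite{HU} extended these bounds to ideals in the linkage class of a complete intersection.

For Gorenstein ideals of grade four there is by now a substantial theory \cite{Reid,CGNW}, including a reversible passage to perfect ideals of grade three \cite{GCNW}. It has not produced a bound of this kind, and for longer resolutions no comparable theory is available. One can still ask whether the length of the resolution alone controls the singular locus.

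This question is part of Hartshorne's conjecture \cite{Hartshorne}, which predicts that a smooth projective variety whose dimension exceeds twice its codimension is a complete intersection. In arbitrary codimension, the results toward the conjecture restrict some further invariant. For example:
\begin{itemize}
\item Faltings \cite{Faltings} bounds the number of equations.
\item Bertram, Ein and Lazarsfeld \cite{BEL} bound their degrees, and Ionescu and Russo \cite{IR} settle the case of quadrics.
\item Hartshorne \cite{Hartshorne}, Erman, Sam and Snowden \cite{ESS}, and recently Fedorov \cite{Fedorov} bound the degree of the variety.
\end{itemize}
The statement closest to ours is \cite[Theorem 3.1]{ESS}. It bounds the height of the singular locus in terms of the grade and the degree of the ideal.

We give a bound that depends only on the length of the resolution and is nearly linear in it. For a homogeneous ideal $I$ of grade $c\geq1$, let $\ell(I)$ be the smaller of the following two numbers: $\log_2(2c)$, and the number of intervals $[2^i,2^{i+1})$ that contain the degree of a minimal generator of $I$.

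\begin{thm}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $R$ be a standard graded polynomial ring over a field of characteristic zero, and let $I\subset R$ be a proper homogeneous ideal that is not a complete intersection. Then there is a prime $\mathfrak p\supseteq I$ such that $(R/I)_{\mathfrak p}$ is not regular and
\[
\operatorname{ht}\mathfrak p\leq C\cdot\ell(I)\cdot\pdim_R R/I .
\]
\end{thm}

\begin{cor}\label{cor:main}
Let $X\subset\PP^N$ be a smooth variety in characteristic zero, with ideal $I_X\subset R$. If $X$ is not a complete intersection, then
\[
\pdim_R R/I_X\geq \frac{N}{C\log_2(2N)} .
\]
\end{cor}

Neither statement assumes that the ring is Cohen--Macaulay. The bound in Theorem~\ref{thm:main} is linear in the projective dimension when the generators have a bounded number of distinct degrees, or degrees of bounded ratio. Linear growth cannot be improved (Example~\ref{ex:segre}). We have not been able to remove the factor $\ell(I)$ in general, and our constant is much too large to reach the range in Hartshorne's conjecture.

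The proof constructs complete intersections that contain $X$ and are smooth along it, one equation at a time. Fedorov \cite[\S3]{Fedorov} does this too, starting from positivity of the normal bundle obtained by Mori theory. We produce the positivity and the equations together. Roughly speaking, positivity up to degree $\tau$ on a general linear section implies that the generators of degree at most $1.9\tau$ have independent differentials. The resolution of the remaining generators then gives positivity up to degree $1.3\tau$. Done directly, each repetition would lose dimension. Two estimates on the Chern polynomial of the normal bundle keep these losses from accumulating.

Section~\ref{sec:background} fixes notation and collects background. The passage from positivity to equations is in \S\ref{sec:to-equations}, and the passage back is in \S\ref{sec:to-positivity}. In \S\ref{sec:start} we prove the two estimates and deduce the theorem. We end with examples in \S\ref{sec:examples}.

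\section{Notation and background}\label{sec:background}

\subsection{The ambient ring}\label{subsec:ambient}

Put $p=\pdim R/I$, $c=\grade I\leq p$ and $\ell=\ell(I)$. By descending to a finitely generated field and extending scalars, we may work over $\CC$.

Suppose that $R/I$ is regular at all primes of height at most $H$ in $R$, where $H\geq 2p+2$. Then $\dim R>H$, since $I$ is not a complete intersection. The associated primes of $I$ have height at most $p$, and any two of them lie in a prime of height at most $2p$. Hence $I$ is prime. Factor out $\dim R-H$ general linear forms. They form a regular sequence on $R/I$, so the graded Betti numbers do not change. The quotient has depth at least two, and it defines a smooth scheme by Bertini's theorem. Theorem~\ref{thm:main} therefore follows from the next statement.

\begin{thm}\label{thm:smooth}
There is an absolute constant $C_0$ such that a smooth irreducible variety $X\subset\PP^N_\CC$ of dimension $n\geq C_0\,p\,\ell$ is a complete intersection. Here $p$ and $\ell$ refer to the ideal $I$ of $X$.
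\end{thm}

Until \S\ref{sec:examples}, we assume that $X$ is smooth, irreducible and \emph{not} a complete intersection. We put
\[
k=2000p,\qquad K=300k,
\]
and we assume that $n\geq K$.

\subsection{Notation for generators and normal bundles}

Let $V$ be the conormal bundle of $X$, let $\cN=V^*$, and let $h$ be the hyperplane class. Projective bundles parametrize quotients of rank one. We write $\pi\colon\PP(\cN)\to X$ for the projection and $\xi$ for the tautological class. Since $\cN(-1)$ is globally generated, $\xi-h$ is nef and $\xi$ is very ample. Pullbacks are omitted from the notation. The parameters $\theta,\tau,t$ are rational, and $E\langle-\theta h\rangle$ denotes a $\QQ$-twisted bundle as in \cite[\S6.2]{PAG}.

Fix minimal generators $f_1,f_2,\ldots$ of $I$, of degrees $a_1\leq a_2\leq\cdots$. We call $f_1,\ldots,f_r$ \emph{independent} if their differentials embed $\bigoplus_{i\leq r}\cO_X(-a_i)$ as a subbundle of $V$. In that case we write $V^{(r)}$ for the quotient.

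\begin{lem}\label{lem:independent}
Let $f_1,\ldots,f_r$ be independent, and let $J$ be the ideal they generate. Then $J$ defines a complete intersection $Y$ that is smooth along $X$, and $V^{(r)}$ is the conormal bundle of $X$ in $Y$. Moreover $r<c$ and $\pdim I/J\leq p$.
\end{lem}

\begin{proof}
Each component of $Y$ has codimension at most $r\leq c\leq n$, so it meets $X$. Along $X$, the scheme $Y$ is smooth of codimension $r$. This gives the first assertions. If $r=c$, then $X$ is a connected component of $Y$, so $X=Y$, contrary to our assumption. Finally, $\pdim I/J\leq\max(p-1,r)$.
\end{proof}

Let $r(\theta)$ be the number of indices with $a_i\leq\theta$. We call $\theta>0$ \emph{admissible} if $f_1,\ldots,f_{r(\theta)}$ are independent. We then put $V_\theta=V^{(r(\theta))}$ and $\cN_\theta=V_\theta^*$, so that there is an exact sequence
\[
0\to\cN_\theta\to\cN\to Q_\theta\to0,\qquad Q_\theta=\bigoplus_{a_i\leq\theta}\cO_X(a_i).
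\]

\begin{definition}
We say that $\mathrm P(\tau)$ holds if $\tau$ is admissible and $\cN_\tau\langle-\tau h\rangle$ is nef on a very general $k$-dimensional linear section of $X$.
\end{definition}

Clearly $\mathrm P(1/2)$ holds. Our goal is to show that $\mathrm P(\tau)$ implies $\mathrm P(1.3\tau)$.

\subsection{Positivity and vanishing}

We use the following results.
\begin{itemize}
\item (Barth \cite{Barth}) The map $H^j(\PP^N,\QQ)\to H^j(X,\QQ)$ is bijective for $j\leq n-c$. So every cycle of codimension $j\leq c$ on $X$ is cohomologous to a multiple of $h^j$.
\item (Ogus \cite{Ogus}, combined with Barth's theorem) For every coherent sheaf $\cF$ and every $i\geq 2c-1$, we have $H^i(\PP^N\setminus X,\cF)=0$.
\item (Khovanskii--Teissier \cite[\S1.6]{PAG}) For nef classes $L,H$ on an irreducible projective variety of dimension $d$, the sequence $L^iH^{d-i}$ is log-concave.
\item (Bloch--Gieseker \cite[\S8.2]{PAG}) If $E$ is a nef $\QQ$-twisted bundle on a projective variety of dimension $d$, then $\int c_d(E)\geq0$.
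\item (Le Potier \cite{LP}, \cite[\S7.3]{PAG}) Let $E,F$ be bundles on a smooth projective variety $W$. Then
\[
H^i(W,\Omega^j_W\otimes E\otimes F)\cong H^i(\PP(E),\Omega^j_{\PP(E)}(1)\otimes F).
\]
If $E$ is ample and $l\geq1$, then $H^i(W,\omega_W\otimes\bigwedge^lE)=0$ for $i>\rank E-l$.
\end{itemize}

We need a standard variant of the last statement.

\begin{lem}\label{lem:LP}
Let $W$ be a smooth projective variety with a nef and big class $h$. Let $E$ be a bundle of rank at most $c$ such that $E\langle-\theta h\rangle$ is nef. If $L\equiv th$ is a line bundle and $t<l\theta$, then
\[
\textstyle H^i(W,\bigwedge^lE^*\otimes L)=0\qquad\text{for } i\leq\dim W-c .
\]
\end{lem}

\begin{proof}
For $l=0$ this is Kawamata--Viehweg vanishing, so let $l\geq1$. Blowing up does not change the cohomology. We may therefore write $(l\theta-t)h\equiv A+\Delta$, where $A$ is ample and $\Delta$ is an effective normal crossing $\QQ$-divisor with $\lfloor\Delta\rfloor=0$. Choose a finite cover $g\colon W'\to W$, with $W'$ smooth, such that $g^*\Delta$ is integral and $g^*L(g^*\Delta)=M^{-l}$ for a line bundle $M$ \cite[\S4.1]{PAG}. Then $M\equiv-\theta h+A/l$, so $E\otimes M$ is ample. The trace splits $\cO_W\to g_*\cO_{W'}(g^*\Delta)$. Hence our group embeds in $H^i(W',\bigwedge^l(E\otimes M)^*)$, which vanishes by Le Potier's theorem and Serre duality.
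\end{proof}

For $j=1$, the next lemma is Siu's bigness criterion \cite[Theorem 2.2.15]{PAG}. The same numerical hypothesis for larger $j$ occurs in \cite{Popovici}.

\begin{lem}\label{lem:big}
Let $Y$ be an irreducible projective variety of dimension $d$. Let $L$ be a nef divisor and $|H|$ a linear system without base points. Suppose that $t>0$, $1\leq j\leq d$, and
\[
0<\binom dj t^j\,L^{d-j}H^j<L^d .
\]
Then $L-tH$ is big on the intersection of $j-1$ very general members of $|H|$.
\end{lem}

\begin{proof}
We may assume that $Y$ is smooth. Choose $t'>t$ satisfying the same inequality, and let $\Pi$ be the intersection of $j$ very general members. Its conormal bundle is $\cO(-H)^{j}$. So vanishing to order $mt'$ along $\Pi$ imposes at most
\[
\binom{\lceil mt'\rceil+j-1}{j}h^0(\Pi,mL)=\binom dj (t')^jL^{d-j}H^j\,\frac{m^d}{d!}+o(m^d)
\]
conditions on sections of $mL$. For large $m$, some nonzero section satisfies them.

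The intersections $Y'$ of $j-1$ members of the system defining $\Pi$ cover $Y$. Hence the section is nonzero on a very general such $Y'$, on which $\Pi$ is a divisor of class $H$. Thus $L-t'H$ is effective on $Y'$. As $L$ is big on $Y'$, so is $L-tH$.
\end{proof}

In both applications we will have $j\geq0.99d$. In that range,
\begin{equation}\label{eq:binomial}
\binom dj^{1/j}\leq(100e)^{1/99}<1.06 .
\end{equation}

\section{From positivity to equations}\label{sec:to-equations}

From now on we fix $\tau$ such that $\mathrm P(\tau)$ holds. In this section $r\geq r(\tau)$, the generators $f_1,\ldots,f_r$ are independent, and $E=V^{(r)}$.

\subsection{Vanishing for conormal bundles}

A smooth subvariety $X'$ of a projective space $\PP$, with conormal bundle $V$, carries exact complexes
\begin{gather}
0\to S^mV\to S^{m-1}V\otimes\Omega^1_\PP\to\cdots\to\Omega^m_\PP|_{X'}\to\Omega^m_{X'}\to0,\label{eq:conormal}\\
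0\to\Omega^j_\PP\to\cO(-j)^{\oplus}\to\cO(-j+1)^{\oplus}\to\cdots\to\cO\to0.\label{eq:euler}
\end{gather}
Here the superscript $\oplus$ denotes a finite direct sum.

\begin{lem}\label{lem:conormal}
We have $H^i(X,E^{\otimes2}\otimes S^mE(t))=0$ for $i\leq3c$, all $m\geq0$, and all integers $t<2\tau$.
\end{lem}

\begin{proof}
These groups vanish for $t\ll0$. By induction on $t$ and on the dimension, we may replace $X$ by a smooth $k$-dimensional linear section $X'$ on which $\cN_\tau\langle-\tau h\rangle$ is nef.

Let $d\in\{0,1,2\}$ and $t<d\tau$. On the $d$-fold fiber product of $\PP(\cN_\tau)$ over $X'$, the line bundle $\cO(1,\ldots,1)\otimes\cO_{X'}(-t)$ is ample. Le Potier's isomorphism, Akizuki--Nakano vanishing and Serre duality give
\[
H^i(X',\Omega^j_{X'}\otimes V_\tau^{\otimes d}(t))=0\qquad\text{for } i+j\leq k-2c .
\]
Induction on $m$, using \eqref{eq:conormal} and \eqref{eq:euler}, now gives
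\[
H^i(X',V_\tau^{\otimes d}\otimes S^mV(t))=0\qquad\text{for } i\leq k-2c .
\]

The kernel of $V_\tau\to E$ is a sum of bundles $\cO(-a_i)$ with $a_i>\tau$. Also $S^mE$ has a Koszul resolution of length at most $r$, whose terms are sums of bundles $S^{m'}V(-a)$ with $a\geq0$. These resolutions give the assertion for $i\leq k-3c-2$.
\end{proof}

\begin{lem}\label{lem:compare}
Let $J=(f_1,\ldots,f_r)$ and let $t<2\tau$ be an integer. Then $H^0(X,E(t))=(I/J)_t$, and $H^i(X,E(t))=0$ for $1\leq i\leq2c$.
\end{lem}

\begin{proof}
Let $\cI$ be the ideal sheaf of $X$ in the complete intersection $Y$ defined by $J$. The module $I/J$ has depth at least $N+1-p\geq2c+2$. So the assertion holds with $\cI$ in place of $E=\cI/\cI^2$. It remains to show that $H^i(Y,\cI^2(t))=0$ for $i\leq2c+1$.

For $l\geq2$, the bundle $\cI^l/\cI^{l+1}=S^lE$ is a summand of $E^{\otimes2}\otimes S^{l-2}E$. By Lemma~\ref{lem:conormal}, the maps $H^i(\cI^{l+1}(t))\to H^i(\cI^l(t))$ are surjective. By Serre duality, $H^i(\cI^2(t))^*$ therefore embeds in
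\[
\varinjlim_l\operatorname{Ext}_Y^{\dim Y-i}(\cI^l,\omega_Y(-t))=H^{\dim Y-i}(Y\setminus X,\omega_Y(-t)).
\]
This group is zero by the theorem of Ogus.
\end{proof}

\subsection{The next generator}

We now show that the differential of the next generator has no zeros. This can be viewed as an analogue, for the conormal module, of the order ideal theorem of Evans and Griffith \cite{EG}.

\begin{prop}\label{prop:equations}
If $\mathrm P(\tau)$ holds, then $1.9\tau$ is admissible.
\end{prop}

\begin{proof}
Suppose that $a=a_{r+1}\leq1.9\tau$, and let $s\in H^0(E(a))$ be the class of $f_{r+1}$. By induction on $r$, it suffices to prove that $s$ vanishes nowhere.

If $s$ has a zero, then it vanishes on an irreducible subvariety $Z\subset X$ of codimension $c$. Apply the projection formula to the Gysin map of a resolution of $Z$. It shows that $[Z]\cup s=0$ in $H^c(X,\Omega^c_X\otimes E(a))$. By Barth's theorem, $[Z]$ is a nonzero multiple of $h^c$. We will reach a contradiction by proving that $h^c\cup s\neq0$ in this group.

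By Lemma~\ref{lem:compare}, we have $s\neq0$ and $H^j(E(a-j-1))=0$ for $0\leq j<c$. The sequences $0\to\Omega^{j+1}_\PP\to\cO(-j-1)^\oplus\to\Omega^j_\PP\to0$ thus give injections
\[
H^0(E(a))\hookrightarrow H^1(\Omega^1_\PP\otimes E(a))\hookrightarrow\cdots\hookrightarrow H^c(\Omega^c_\PP\otimes E(a)).
\]
Up to a nonzero scalar, the composite is cup product with $h^c$.

It remains to see that $H^c(\Omega^c_\PP\otimes E(a))\to H^c(\Omega^c_X\otimes E(a))$ is injective. By \eqref{eq:conormal}, it is enough that
\[
H^{c+l-1}(E\otimes S^lV\otimes\Omega_\PP^{c-l}(a))=0\qquad\text{for }1\leq l\leq c .
\]
The bundle $S^lV$ is filtered by nonpositive twists of the bundles $S^mE$. Using \eqref{eq:euler}, we are reduced to the groups $H^i(E\otimes S^mE(t))$ with $1\leq i\leq2c-1$ and $t\leq a$. They vanish by Lemma~\ref{lem:conormal} if $m\geq1$, and by Lemma~\ref{lem:compare} if $m=0$.
\end{proof}

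\section{From equations to positivity}\label{sec:to-positivity}

\subsection{Test varieties}

By Proposition~\ref{prop:equations}, we may form the subvariety
\[
B=\PP(Q_{1.9\tau})\subset\PP(\cN),
\]
which may be empty.

\begin{definition}
A \emph{test variety} is an irreducible closed subvariety $T\subset\PP(\cN)$ of dimension $w\geq1$ that is not contained in $B$ and is generically finite over $\pi(T)$. Its \emph{slope} is $(\xi h^{w-1}\cdot T)/(h^w\cdot T)$. For $d\geq1$, we say that $\mathrm S(\theta,d)$ holds if every test variety of dimension at least $d$ has slope greater than $\theta$.
\end{definition}

Let $U\not\subset B$ be any irreducible closed subvariety of $\PP(\cN)$, and put $u_i=\xi^ih^{\dim U-i}\cdot U$. Suppose that $u_i>0$ and $i<\dim U$. Then cutting $U$ by $i$ general members of $|\xi|$ gives a test variety of slope $u_{i+1}/u_i$. These ratios are nonincreasing in $i$.

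\begin{prop}\label{prop:nef}
Let $\theta\leq1.9\tau$, and assume $\mathrm S(1.1\theta,d)$. Let $W\subseteq X$ be an irreducible closed subvariety of dimension $w\geq d+2K$. Then $\cN_\theta\langle-\theta h\rangle$ is nef on a very general $k$-dimensional linear section of $W$.
\end{prop}

\begin{proof}
Let $\zeta$ be the tautological class on $\PP(\cN_\theta)$, and put $\lambda=\zeta-\theta h$. Let $\GG$ be the Grassmannian of linear spaces of codimension $w-k$ in $\PP^N$.

Suppose that the conclusion fails. Hilbert schemes have countably many components. So there is an irreducible family of pairs $(\Gamma,\Lambda)$, dominating $\GG$, in which $\Gamma\subset\PP(\cN_\theta)$ is an irreducible curve over $W\cap\Lambda$ with $\lambda\cdot\Gamma<0$. Let $\mathcal B$ be the set of pairs $(y,\Lambda)$ with $y\in\Gamma$, and let $U$ be the closure of its image in $\PP(\cN_\theta)$. No $\Gamma$ lies in a fiber over $X$. Hence the image of $U$ in $X$ has dimension at least $w-k+1$.

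\emph{Step 1.} Put $m=k+c$. Let $\Lambda'$ be a very general linear space of codimension $w-k-m$, and let $U'$ be the part of $U$ over $\Lambda'$. It is irreducible by Bertini's theorem. We claim that $\lambda$ is not big on $U'$.

For general $y\in U$, let $\GG_y\subset\GG$ consist of the spaces through the image of $y$. We have $\dim\mathcal B\geq\dim\GG+1$ and $\dim U\leq w+c-1$. So the fiber $\mathcal B_y$ has codimension at most $m$ in the Grassmannian $\GG_y$.

If $\Lambda'$ passes through the image of $y$, the members of $\GG_y$ contained in $\Lambda'$ form a Grassmannian $\operatorname{Gr}(b,b+m)$, where $b=N-w+k\geq m$. Every Schubert class of codimension at most $m$ restricts to a nonzero Schubert class on it. By Kleiman's transversality theorem, it meets $\mathcal B_y$ when $\Lambda'$ is general. Thus a general point of $U'$ lies on a curve in $U'$ on which $\lambda$ is negative. This proves the claim.

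\emph{Step 2.} On $U$, form the bundle $\cW=\cN/\ker(\cN_\theta\to\cO(\zeta))$. It is an extension
\[
0\to\cO(\zeta)\to\cW\to Q_\theta\to0 .
\]
The variety $\PP(\cW)$ maps birationally onto a subvariety $\widetilde U\subset\PP(\cN)$. If $\widetilde U$ were contained in $B$, then $\cO(\zeta)|_U$ would be a quotient of $\bigoplus_{\theta<a_i\leq1.9\tau}\cO(a_i)$, and $\lambda$ would be nef on $U$. Hence $\widetilde U\not\subset B$.

We claim that $\xi-\theta h$ is not big on the part $\widetilde U'$ of $\widetilde U$ over $\Lambda'$. Otherwise $S^l\cW(-l\theta')$ has a nonzero section on $U'$ for some $l>0$ and $\theta'>\theta$. The bundle $S^l\cW$ is filtered by line bundles $\cO(j\zeta+ah)$ with $j\geq0$ and $a\leq(l-j)\theta$. So $j\lambda-l(\theta'-\theta)h$ is pseudoeffective on $U'$ for some $j$, and necessarily $j>0$. As $\lambda+bh$ is ample for $b\gg0$, it follows that $\lambda$ is big on $U'$. This contradicts Step~1.

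\emph{Step 3.} We have $\dim\widetilde U'\leq k+m+c\leq3k$. Put $j=K-\dim\widetilde U'+1$ and $u_i=\xi^ih^{\dim\widetilde U-i}\cdot\widetilde U$, and note that $u_{K-j}>0$. Apply Lemma~\ref{lem:big}, with $L=\xi$ and $H=h$, to a very general $K$-dimensional linear section of $\widetilde U$. By Step~2 and \eqref{eq:binomial},
\[
u_K\leq(1.06\,\theta)^j\,u_{K-j}.
\]
Log-concavity gives $u_K/u_{K-1}\leq1.06\,\theta$. So $K-1$ general members of $|\xi|$ cut out on $\widetilde U$ a test variety of slope at most $1.06\,\theta$. Its dimension is at least $w-k-K\geq d$, which contradicts $\mathrm S(1.1\theta,d)$.
\end{proof}

\subsection{Using the resolution}

Let $r=r(1.9\tau)$, $E=V^{(r)}$ and $M=I/(f_1,\ldots,f_r)$. The module $M$ is generated in degrees greater than $1.9\tau$. For $0\leq j\leq r$, let $Y_j$ be defined by $f_1,\ldots,f_j$, and put
\[
\cF_j=\widetilde M\otimes^{\mathbf L}_{\cO_{Y_j}}\cO_X .
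\]
These are perfect complexes on $X$, because $Y_j$ is smooth along $X$. The homology sheaves of $\cF_r$ are $\mathcal H_{l-1}(\cF_r)=\bigwedge^lE$ for $l\geq1$. Change of rings along a hypersurface gives exact triangles
\begin{equation}\label{eq:triangle}
\cF_j(-a_j)[1]\to\cF_{j-1}\to\cF_j\to\cF_j(-a_j)[2],
\end{equation}
whose last maps are the operators of \cite{Eisenbud}. Consequently each $\cF_j$ is an iterated extension of complexes
\begin{equation}\label{eq:pieces}
\textstyle\bigwedge^lE(-a)[b],\qquad l\geq1,\quad a\geq0,\quad 0\leq b\leq c .
\end{equation}

\begin{lem}\label{lem:nosections}
Let $0<\theta\leq\tau$. Let $W$ be a smooth projective variety of dimension $20p$, with a morphism to $X$ that is generically finite onto its image. Suppose that $\cN_\theta\langle-\theta h\rangle$ is nef on $W$. Then $H^0(W,E\otimes L_0)=0$ for every line bundle $L_0\equiv1.6\,\theta h$.
\end{lem}

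\begin{proof}
All cohomology is taken on $W$, and $L$ denotes a line bundle with $L\equiv th$. The kernel $F$ of $V_\theta\to E$ is a sum of bundles $\cO(-a_i)$ with $a_i>\theta$. Resolve $\bigwedge^lE$ by the bundles $\bigwedge^{l-m}V_\theta\otimes S^mF$. Lemma~\ref{lem:LP} then gives
\begin{equation}\label{eq:wedge}
\textstyle H^i(\bigwedge^lE\otimes L)=0\qquad\text{for }i\leq18p\text{ and }t<l\theta .
\end{equation}

Put $\alpha=\tau/(4c)$. We claim that $H^i(\cF_j\otimes L)=0$ whenever $i\leq17p$ and either $t<0$ or
\begin{equation}\label{eq:region}
t+\tfrac12(i+j+c)\alpha\leq1.9\tau .
\end{equation}
If $t<0$ or $i<-c$, this follows from \eqref{eq:pieces} and \eqref{eq:wedge}. We may thus assume that $t\geq0$, $i\geq-c$, and \eqref{eq:region} holds. In particular $t\leq1.9\tau$ and $i\leq15c$. We argue by induction on $j$.

The complex $\cF_0$ is the restriction to $X$ of the minimal free resolution of $M$ over $R$. This resolution has length at most $p$, and its terms are sums of bundles $\cO(-a)$ with $a>1.9\tau$. So the case $j=0$ follows from Kawamata--Viehweg vanishing.

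Let $j\geq1$. If $a_j\leq\alpha$, we use the following exact sequence from \eqref{eq:triangle}:
\[
H^{i-2}(\cF_j\otimes L(a_j))\to H^i(\cF_j\otimes L)\to H^{i-1}(\cF_{j-1}\otimes L(a_j)).
\]
Both outer terms satisfy \eqref{eq:region}, so we conclude by increasing induction on $i$. If $a_j>\alpha$, we use instead
\[
H^i(\cF_{j-1}\otimes L)\to H^i(\cF_j\otimes L)\to H^{i+2}(\cF_j\otimes L(-a_j)).
\]
Again both outer terms satisfy \eqref{eq:region}, and $i+2\leq17p$. We conclude by increasing induction on $\lfloor t\rfloor$. This proves the claim.

Since $1.6\theta+c\alpha\leq1.9\tau$, the claim gives $H^0(\cF_r\otimes L_0)=0$. The obstructions to lifting a section of $E\otimes L_0$ to this group lie in $H^l(\bigwedge^lE\otimes L_0)$ for $l\geq2$. They vanish by \eqref{eq:wedge}.
\end{proof}

\begin{prop}\label{prop:grow}
If $\theta\leq\tau$, then $\mathrm S(1.1\theta,d)$ implies $\mathrm S(1.5\theta,d+2K)$.
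\end{prop}

\begin{proof}
Suppose that $T$ is a test variety of dimension at least $d+2K$ and slope at most $1.5\theta$. Replace $T$ by its part over a very general $k$-dimensional linear section of $\pi(T)$. The slope does not change, and $\cN_\theta\langle-\theta h\rangle$ is now nef on $T$ by Proposition~\ref{prop:nef}.

Put $j=k-20p+1$. By log-concavity, $h^{k-j}\xi^j\leq(1.5\theta)^jh^k$ on $T$. We have $1.06\cdot1.5<1.6$. So by \eqref{eq:binomial}, Lemma~\ref{lem:big} applies with $L=h$, $H=\xi$ and $t=1/(1.6\theta)$. It gives a test variety $T'\subset T$ of dimension $20p$ on which $1.6\,\theta h-\xi$ is big.

There is a generically finite surjection $W\to T'$, with $W$ smooth and projective, and an effective divisor $D\equiv1.6\,\theta h-\xi$ on $W$. The composite $\cO(-\xi)\to V\to E$ is nonzero on $W$, because $T'\not\subset B$. Hence $E\otimes\cO(\xi+D)$ has a nonzero section. This contradicts Lemma~\ref{lem:nosections}.
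\end{proof}

\section{Existence of a suitable starting slope}\label{sec:start}

The statement $\mathrm S(1/2,1)$ holds because $\xi-h$ is nef. Starting there, Proposition~\ref{prop:grow} would need about $\log\tau$ steps to reach slope $\tau$. We now reduce the number of steps to $O(\ell)$. The idea of combining Barth's theorem with positivity of Segre numbers goes back to work in codimension two; see \cite{HS}.

\subsection{The Chern polynomial}

Let $c'=\rank\cN_\tau$. By Barth's theorem, $c_i(\cN_\tau\langle-\tau h\rangle)=e_ih^i$ with $e_i\in\QQ$. By $\mathrm P(\tau)$, all $e_i$ are nonnegative. Put
\[
\varphi(x)=\sum_{i=0}^{c'}e_i(\tau-x)^{c'-i},\qquad
\Phi_\theta(x)=\varphi(x)\prod_{\theta<a_i\leq\tau}(a_i-x)\quad(0\leq\theta\leq\tau).
\]
We set $\cN_0=\cN$. Suppose that $L$ is a quotient line bundle of $\cN_\theta$ on a $w$-dimensional projective variety over $X$. Then the top Chern class of $\cN_\theta\otimes L^{-1}$ is zero. This means that
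\begin{equation}\label{eq:recurrence}
\text{the functional $x^i\mapsto L^ih^{w-i}$ kills all multiples of $\Phi_\theta$ of degree $\leq w$.}
\end{equation}

For $a>0$, $a\neq1$ and $|z|=1$, we have
\begin{equation}\label{eq:factor}
\frac{|z-a|^2}{|1-a|^2}=1+\frac{a}{(1-a)^2}|z-1|^2 .
\end{equation}
The coefficient $a/(1-a)^2$ is at most $2$ when $a\notin(1/2,2)$. Since the $e_i$ are nonnegative, it follows that
\begin{equation}\label{eq:phi}
|\varphi(\rho z)|\leq\varphi(\rho)\,(1+2|z-1|^2)^{c'/2}\qquad(0<\rho\leq\tau/2,\ |z|=1).
\end{equation}
Also, $\varphi$ has no zero with $|x|\leq\tau/(2c)$. Indeed, each of the powers $(\tau-x)^{c'-i}$ has positive real part there.

\subsection{Crossing a gap between degrees}

\begin{lem}\label{lem:gap}
Let $\theta<\theta'\leq\tau/2$, and suppose that no $a_i$ lies in $(\theta/2,2\theta')$. Then $\mathrm S(\theta,d)$ implies $\mathrm S(\theta',d+K)$.
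\end{lem}

\begin{proof}
Suppose that $T$ is a test variety of dimension $w\geq d+K$ and slope at most $\theta'$. Put $u_i=\xi^ih^{w-i}\cdot T$. By $\mathrm S(\theta,d)$, the ratios $u_{i+1}/u_i$ lie in $(\theta,\theta']$ for $i<K$.

Let $D=9c$. Choose a real number $\rho\in(\theta,\theta']$ such that the sequence $y_i=u_i\rho^{-i}$ satisfies $y_{2D}=y_{K-2D}$, and scale the sequence so that this value is $1$. By log-concavity, $y_i\geq1$ for $2D\leq i\leq K-2D$, and $0<y_i\leq1$ for the other $i$ in $[0,K]$.

The polynomial
\[
\kappa(z)=\frac{\Phi_0(\rho z)}{\Phi_0(\rho)}\Bigl(\frac{1+z}{2}\Bigr)^{8c}
\]
has degree $D$, and $\kappa(1)=1$. On the unit circle we have $|(1+z)/2|^2=1-|z-1|^2/4$. So \eqref{eq:factor} and \eqref{eq:phi} give $|\kappa|\leq1$ there. Bernstein's inequality then gives $|1-\kappa(z)|\leq D|1-z|$ on the circle.

Define $\eta(z)=\sum\eta_iz^i$ as follows. Let $\eta_i=0$ for $i\leq0$ and for $i\geq K-D$, let $\eta_i=1$ for $D\leq i\leq K-2D$, and interpolate linearly. Write $(1-\kappa)\eta=\sum\psi_iz^i$. Then $\psi_i=0$ for $2D\leq i\leq K-2D$, so at most $4D$ of these coefficients are nonzero. By Parseval's identity,
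\[
\sum\psi_i^2\leq D^2\sum(\eta_i-\eta_{i-1})^2=2D,
\]
and hence $\sum|\psi_i|\leq3D$. By \eqref{eq:recurrence}, the functional $z^i\mapsto y_i$ kills $\kappa\eta$. Therefore
\[
K-4D\leq\sum\eta_iy_i=\sum\psi_iy_i\leq3D,
\]
which is false.
\end{proof}

\subsection{A starting point for arbitrary degrees}

There need not be any gaps between the degrees. The next lemma does without them, using a product of Dirichlet kernels in the manner of Ingham \cite{Ingham}.

\begin{lem}\label{lem:start}
There is an absolute constant $C_1$ such that $\mathrm S\bigl(\tau/(32c),\,C_1c\log_2(2c)\bigr)$ holds.
\end{lem}

\begin{proof}
For $a>0$, put $\delta(a)=\min(1,|a-1|)$. For $\theta>0$, consider the list of $c$ numbers that consists of $\delta(a_i/\theta)$ for each $a_i\leq\tau$, together with $c'$ copies of $1$. Denote this list by $\delta_1,\ldots,\delta_c$, and put $\Sigma=\sum\delta_i^{-1}\geq c$.

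Let $\theta_1=\tau/(16c)$. Remove from $[\theta_1,2\theta_1]$ the points within $\theta_1/(4c)$ of some $a_i\leq\tau$. At least half of the interval remains, and on it each $\delta_i^{-1}$ has average $O(\log2c)$. We can therefore fix a rational $\theta\in[\theta_1,2\theta_1]$ with $\Sigma=O(c\log2c)$.

Suppose that $T$ is a test variety of dimension $w\geq1100\Sigma$ and slope at most $\theta/2$. It suffices to derive a contradiction. Put $r=r(\theta)$ and
\[
q(z)=\prod_{i\leq r}(z-a_i/\theta),\qquad P(z)=\Phi_\theta(\theta z).
\]

\emph{Step 1: a bound from Segre numbers.} The map $\cN_\theta\to\cO(\xi)$ is nonzero on $T$, since $T\not\subset B$. On a suitable resolution of $T$, its image is a line bundle $L$. The bundle $\cW=\cN/\ker(\cN_\theta\to L)$ is globally generated and is an extension of $Q_\theta$ by $L$. It is also a subsheaf of $Q_\theta\oplus\cO(\xi)$, of the same rank.

For $0\leq i\leq w$, let $s_i$ be the volume of $\cO_{\PP(\cW)}(1)$ over a general $i$-dimensional linear section, and let $v_i=L^ih^{w-i}$. Divide both by $\theta^i(h^w\cdot T)$, so that $v_0=1$. The extension gives
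\begin{equation}\label{eq:segre}
\sum s_iz^i\equiv\Bigl(\sum v_iz^i\Bigr)\prod_{i\leq r}(1-a_iz/\theta)^{-1}\pmod{z^{w+1}} .
\end{equation}
The inclusion shows that $s_i$ is at most the corresponding volume for $Q_\theta\oplus\cO(\xi)$. Moreover $\xi^ih^{w-i}\leq(\theta/2)^ih^w$ on $T$. Hence $s_i\geq0$ and $\sum s_i\leq2/q(1)$.

Let $\nu$ be the functional $z^i\mapsto v_i$, and let $g$ be a polynomial of degree at most $w$. By \eqref{eq:segre}, $\nu(g)$ is the sum over $i$ of $s_i$ times the coefficient of $z^{i+r}$ in $qg$. So
\[
|\nu(g)|\leq\frac{2}{q(1)}\max_{|z|=1}|q(z)g(z)| .
\]
On the other hand, if $g\equiv1\pmod P$, then $\nu(g)=1$ by \eqref{eq:recurrence}. It remains to find such a $g$ with $|qg|<q(1)/2$ on the unit circle.

\emph{Step 2: a multiplier.} Let $D_m(z)=(1+z+\cdots+z^{m-1})/m$, where $m\geq2$. For $z=e^{2\sqrt{-1}\phi}$, the partial fraction expansion of $\csc^2(m\phi)$ gives
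\[
|D_m(z)|^{-2}=1+\sin^2\phi\sum_{j=1}^{m-1}\csc^2\Bigl(\phi+\frac{j\pi}{m}\Bigr)\geq1+\frac{m^2}{4\pi^2}|z-1|^2 .
\]
The inequality holds because one of the angles in the sum is within $\pi/m$ of a multiple of $\pi$.

Put $m_i=\lceil9/\delta_i\rceil$ and $\kappa=\prod_iD_{m_i}$, so that $\sum m_i\leq10\Sigma$. We have $a/(1-a)^2\leq2/\delta(a)^2$. Hence \eqref{eq:factor} and \eqref{eq:phi} give
\begin{equation}\label{eq:circle}
|\kappa q|\leq q(1)\quad\text{and}\quad|\kappa qP|\leq q(1)|P(1)|\qquad\text{on the unit circle}.
\end{equation}

\emph{Step 3: interpolation.} Put $\delta_0=\frac12\min\delta_i\geq1/(2\Sigma)$. Let $\gamma$ be the oriented boundary of the region
\[
\{|y|\geq2\}\cup\{|\arg(y-1-\delta_0)|\leq\pi/4\}.
\]
Each zero $b$ of $P$ either is real and at least $1+2\delta_0$, or has $|b|>4$. So $b$ lies inside the region, and $|y-b|\geq|b-1|/3$ for $y\in\gamma$.

For $y\in\gamma$, write $\sigma=|y-1|$. Then $\delta_0\leq\sigma\leq3$ and $|y|-1\geq\sigma/3$. It follows that $|y|\geq e^{\sigma/5}$ and $|D_m(y)|\geq1/3$. Also $|D_m(y)-1|\leq2m\sigma$ when $m\sigma\leq1$. A complex number $x$ with $|1+x|\geq1/3$ satisfies $|1+x|\geq e^{-3|x|}$. Applying this to each factor of $P$ and $\kappa$, we get
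\begin{equation}\label{eq:contour}
|P(y)|\geq e^{-3\sigma\Sigma}|P(1)|,\qquad|\kappa(y)|\geq e^{-60\sigma\Sigma}.
\end{equation}

Let $\mu=\lceil1000\Sigma\rceil$, and define
\[
g(z)=\frac{z^\mu\kappa(z)}{2\pi\sqrt{-1}}\int_\gamma\Bigl(1-\frac{P(z)}{P(y)}\Bigr)\frac{dy}{y^\mu\kappa(y)(y-z)} .
\]
This is a polynomial of degree at most $\mu+10\Sigma+c\leq w$. The function $y^{-\mu}\kappa(y)^{-1}$ is holomorphic on the region and vanishes at infinity. So Cauchy's formula gives $g\equiv1\pmod P$. For $|z|=1$, the estimates \eqref{eq:circle} and \eqref{eq:contour} give
\[
\frac{|q(z)g(z)|}{q(1)}\leq\frac1{2\pi}\int_\gamma\frac6\sigma\,e^{(63-200)\sigma\Sigma}\,|dy|\leq\frac1{2\pi}\int_\gamma12\Sigma\,e^{-100\sigma\Sigma}\,|dy| .
\]
Each of the two segments of $\gamma$ contributes at most $0.12$ to the last integral. The circular arc has $\sigma\geq1$ and contributes less than $0.01$. So $|qg|<q(1)/2$ on the unit circle, as required.
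\end{proof}

\subsection{Proof of Theorem~\ref{thm:smooth}}

Assume $\mathrm P(\tau)$. We first show that $\mathrm S(1.1\tau,d)$ holds for some $d\leq C_2\,p\,\ell$, where $C_2$ is an absolute constant. By Proposition~\ref{prop:grow}, we can multiply any slope bound up to $1.1\tau$ by $1.3$, at the cost of adding $2K$ to $d$.

If $\ell=\log_2(2c)$, start from Lemma~\ref{lem:start}. Then $O(\ell)$ applications of Proposition~\ref{prop:grow} suffice.

Otherwise the degrees $a_i$ lie in $\ell$ dyadic intervals, and we start from $\mathrm S(1/2,1)$. The union of $[\tau/4,1.1\tau]$ and all the intervals $[a_i/4,4a_i]$ is covered by $\ell+1$ intervals of the form $[x,32x]$. Proposition~\ref{prop:grow} crosses each of these in a bounded number of steps. Lemma~\ref{lem:gap} crosses each remaining part of $[1/2,1.1\tau]$ in one step. Again the total is $O(\ell)$ steps.

One more application of Proposition~\ref{prop:grow} gives $\mathrm S(1.5\tau,d+2K)$. Choose $C_0$ so large that $n\geq C_2\,p\,\ell+4K$. This choice does not depend on $\tau$. Propositions~\ref{prop:equations} and~\ref{prop:nef}, the latter with $W=X$ and $\theta=1.3\tau$, now give $\mathrm P(1.3\tau)$.

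Since $\mathrm P(1/2)$ holds, arbitrarily large numbers are admissible. Thus all the minimal generators of $I$ are independent. By Lemma~\ref{lem:independent} there are fewer than $c$ of them, which is absurd. This proves Theorem~\ref{thm:smooth}, and Theorem~\ref{thm:main} follows by \S\ref{subsec:ambient}. For Corollary~\ref{cor:main}, note that the only singular prime has height $N+1$ and that $\ell\leq\log_2(2N)$. \qed

\section{Examples}\label{sec:examples}

\begin{example}\label{ex:segre}
Let $I$ be generated by the $2\times2$ minors of a generic $2\times(p+1)$ matrix, where $p\geq2$. Then $\pdim R/I=p$ and $\ell(I)=1$. The only singular point is the origin, which has height $2p+2$.

Let $\beta(p)$ be the largest height of the singular locus among homogeneous ideals with $\pdim R/I\leq p$ that are not complete intersections. This example and Theorem~\ref{thm:main} give
\[
2p+2\leq\beta(p)\leq Cp\log_2(2p).
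\]
\end{example}

\begin{example}\label{ex:four}
Theorem~\ref{thm:main} gives a single bound for all homogeneous Gorenstein ideals of grade four that are not complete intersections, whatever their format or linkage class. For the submaximal minors of a generic square matrix of size at least three, the singular locus has height $9$. For the ideal in eleven variables generated by a general quadric and the five submaximal pfaffians of a generic $5\times5$ skew matrix, it has height $11$. Hartshorne's conjecture predicts that the height never exceeds $13$.
\end{example}

We do not know whether $\beta(p)$ grows linearly. In our argument the logarithm arises only in \S\ref{sec:start}, and only for ideals whose generators occupy many different scales of degree.

\end{document}
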